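\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\newcommand{\hT}{\widehat T}
\newcommand{\LG}{{}^L G}
\newcommand{\LH}{{}^L H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}

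\title{Automorphic Induction for Semisimple Groups\\
and Cuspidal Representations of Type $A_{\fq}(\lambda)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Langlands functoriality from a maximal torus to a quasi-split semisimple group of any type over any number field, for characters that are sufficiently ramified and regular at a few auxiliary places. The tori allowed include all anisotropic tori split by a cyclic extension of prime power degree. As an application we construct cuspidal representations whose archimedean component is a tempered $A_{\fq}(\lambda)$. It follows that every quasi-split, absolutely simple, simply connected group over an arbitrary number field, with the possible exception of $SL(2m+1)$, has a congruence subgroup with nonzero cuspidal cohomology with trivial coefficients.

\medskip\noindent
{\it Key words:} automorphic induction; endoscopy; cuspidal cohomology

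\noindent
{\it Mathematics Subject Classification:} 11F70; 11F75; 22E55
\end{abstract}

\section{Introduction}

A unitary representation of a semisimple Lie group $G_\infty$ acquires arithmetic meaning when it occurs in the cuspidal spectrum of $L^2(G_\infty/\Gamma)$ for a congruence subgroup $\Gamma$. For the representations $A_{\fq}(\lambda)$ such an occurrence amounts to the nonvanishing of cuspidal cohomology of $\Gamma$ \cite{VZ}. If $G_\infty$ has a discrete series, counting arguments produce many of them. Otherwise, for instance as soon as the ground field has a complex place, they all have Plancherel measure zero, and one usually has to import them from another group.

{\O}rsted and Speh \cite{OS} import them from a larger group. They restrict a residual representation of $SL(4,\R)$ to $GL(2,\C)$ and so recover the nonvanishing of cuspidal cohomology for congruence subgroups of $GL(2,\Z[i])$, and they ask for similar constructions in other situations. The local theory of such restrictions has since been carried far, see for example \cite{Os,Ki}. The global question is which groups, over which number fields, have cuspidal representations of type $A_{\fq}(\lambda)$ at all, and it is open in general. Lefschetz numbers of rational automorphisms answer it in many cases \cite{RS,BS}. Together with base change they give the theorem of Borel, Labesse and Schwermer \cite{BLS}, which covers split groups over fields reached from a totally real field by a tower of cyclic or cubic extensions. Over an arbitrary field there are results for $SL(2)$ and $SL(2n)$ \cite{LSch,Cl}, which rest on automorphic induction.

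In this paper we import the representations from a torus, and for this we establish automorphic induction for groups of every type. Let $G$ be a quasi-split semisimple group over a number field $F$ and $T$ a maximal torus. An automorphic character of $T$ defines a parameter $\varphi\colon W_F\to\LG$, and functoriality predicts an automorphic representation of $G$ whose Satake parameters are those of $\varphi$. We prove this, with a cuspidal representation, for a class of tori which we call good, and for characters subject to conditions at a fixed finite set of places (Theorem~\ref{main}). For an anisotropic torus split by a cyclic extension of prime power degree, any two inert finite places will do. Nothing is required at the remaining finite places or at infinity.

For $GL(2)$ and $SL(2)$ such liftings are classical \cite{JL,LL}, and for $GL(n)$ they are due to Kazhdan \cite{Ka} and Arthur--Clozel \cite{AC}. For classical groups they can be approached from $GL(n)$ by descent \cite{GRS} or through Arthur's classification \cite{A4}. We know of no earlier result of this generality, in particular none for $F_4$, $E_6$, $E_7$ and $E_8$.

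The application is Theorem~\ref{coh}. If $G$ is quasi-split, absolutely simple and simply connected, and $G\ne SL(2m+1)$, then over every number field it has cuspidal cohomology with trivial coefficients, in every degree in which tempered representations can contribute. With regular coefficients the same holds for the inner forms which are quasi-split at the finite places. These include all forms of $G_2$, $F_4$ and $E_8$ (Theorem~\ref{inner}).

The proof passes from $T$ to $G$ through a chain of endoscopic groups. For a torus of $E_8$ on which a quadratic extension acts by $-1$, the root systems in the chain are
\[
\emptyset\subset 8A_1\subset 2D_4\subset D_8\subset E_8 .
\]
The obstacle to iterating endoscopy is cancellation, since we have no multiplicity formula for the groups in the middle. We avoid it by working only with test functions of positive type whose transfers are again of positive type. They are Fourier transforms of nonnegative functions supported on conjugates of a Kostant section. At infinity the Whittaker multiplicity plays the same role. Only the strongly regular elliptic terms of the trace formula occur, so the weighted fundamental lemma is not needed.

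Several ingredients are borrowed. Isolating an endoscopic group with an unstable test function goes back to \cite{LL,Ka}, and chains of endoscopic groups appear in \cite{Fe}. Cusp forms were built from the Fourier transform by Harish-Chandra \cite{HC}. The link between regular nilpotent elements, generic representations and transfer factors comes from \cite{Ro,Sha,K2}, and the use of Iwahori functions with regular support from \cite{Fl}.

We do not identify the local components of the lift at the ramified places. Nor do we reach nontempered representations, such as the representation $A_{\fq}$ of $SL(4,\R)$ studied in \cite{OS}.

The sections are arranged as follows. In Section~\ref{s2} we state the main theorem and set up the chain of groups. Sections~\ref{s3} and~\ref{s4} contain the local results at the finite and at the archimedean places. In Section~\ref{s5} we carry out one step of the lifting, and in Section~\ref{s6} we go up the chain. Section~\ref{s7} gives the application to cohomology.

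\section{Notation and generalities}\label{s2}

\noindent{\bf 2.1.} Let $F$ be a number field with ad\`eles $\A$ and Weil group $W_F$, and put $F_\infty=F\otimes\R$. All groups are connected and reductive over $F$, and until {\bf 7.3} they are quasi-split. We write $\LG=\hG\rtimes W_F$, where $\hG$ has a pinning with maximal torus $\hT$, roots $R$ and Weyl group $W$. A representation of $G(F_\infty)$ is \emph{generic} if it has a Whittaker functional for some Whittaker datum.

\para{Definition.} A parameter $\varphi\colon W_F\to\LG$ with bounded projection to $\hG$ is \emph{monomial} if its image normalizes $\hT$.

\medskip
Through such a $\varphi$ the group $W_F$ acts on $\hT$. The action factors through a faithful action of a finite Galois group $\Sigma=\mathrm{Gal}(E/F)$, and $G$ splits over $E$. The $F$-torus $T$ dual to this action is the \emph{type} of $\varphi$. If $T$ is a maximal torus of $G$, the monomial parameters of type $T$ arise from the unitary automorphic characters of $T$ through an embedding ${}^LT\to\LG$ \cite[2.6]{LS}.

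On $W_E$ the parameter has values in $\hT$, so each $\alpha\in R$ gives a Hecke character $\alpha\circ\varphi$ of $E$. For a finite place $u$ of $F$ we fix a place of $E$ above it, with completion $E_u$ and decomposition group $\Sigma_u$. Let $n_u(\alpha)$ be the exponent of the conductor of $\alpha\circ\varphi$ at this place.

\para{2.2. Definition.} A root system $R$ with an action of $\Sigma$ is \emph{good} if it is empty, or if there is a $\Sigma$-invariant homomorphism $s\colon\Z R\to\C^\times$, $s\neq1$, such that $R_s=\{\alpha\in R: s(\alpha)=1\}$ is good. The type $T$ is good if the roots of $\hG$ are.

\begin{lemma}\label{good}
$R$ is good in each of the following cases:
\begin{enumerate}\itemsep=0pt
\item[a)] the order of $\Sigma$ is a power of a prime $\ell$;
\item[b)] there is a positive system $R^+$ which every element of $\Sigma$ maps to $R^+$ or to $-R^+$.
\end{enumerate}
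\end{lemma}

\begin{proof}
In case a), $\Sigma$ has a nontrivial fixed point in $\mathrm{Hom}(\Z R,\mu_\ell)$. In case b), take $s(\alpha)=(-1)^{\mathrm{ht}(\alpha)}$. In both cases $R_s$ is smaller than $R$ and satisfies the same hypothesis.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be quasi-split and semisimple, and let $T$ be a good type. Let $U$ be a finite set of at least two finite places such that $T$ is anisotropic over $F_u$ for all $u\in U$ and the indices $[\Sigma:\Sigma_u]$ have greatest common divisor $1$. For every $c\ge0$ there is an $N$ with the following property. If $\varphi$ is a monomial parameter of type $T$ with
\[
n_u(\alpha)\ge N,\qquad |n_u(\alpha)-n_u(\alpha')|\le c\qquad (u\in U,\ \alpha,\alpha'\in R),
\]
then $G(\A)$ has a cuspidal automorphic representation $\pi$ such that
\begin{enumerate}\itemsep=0pt
\item[\rm 1.] for almost all $v$, $\pi_v$ is unramified with Satake parameter $\varphi(\mathrm{Frob}_v)$;
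\item[\rm 2.] $\pi_\infty$ is generic and has the infinitesimal character attached to $\varphi$;
\item[\rm 3.] $\pi_u$ is supercuspidal for $u\in U$.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{s6}.

\para{2.3.} Suppose that $G$ is reductive with simply connected derived group, and that $T$ is anisotropic modulo the center. A homomorphism $s$ as in {\bf 2.2} is a $\Sigma$-fixed point of $\hT_{\rm ad}=\hT/Z(\hG)$. Lift it to $\hT$ and put
\[
\hH=\mathrm{Cent}(s,\hG)^\circ,\qquad \cH=\hH\cdot\varphi(W_F).
\]
These groups depend only on $T$ and $s$. The cocycle $\sigma\mapsto s^{-1}\sigma(s)$ has values in $Z(\hG)$ and defines a character $\omega$ of finite order of $G(\A)/G(F)$, which is trivial at the places split in $E$. We obtain an elliptic endoscopic datum $(H,\cH,s)$ for the pair $(G,\omega)$, in the sense of \cite{KS} with trivial automorphism. The group $H$ is quasi-split and splits over $E$, and $\hH$ has the roots $R_s$.

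There is an $L$-isomorphism $\xi\colon\LH\to\cH$. Modulo the torus $Z(\hG)$ this is \cite[Proposition~1]{L1}, and it lifts through that torus by \cite{La}. We take $\xi$ bounded on $W_F$. Then $\varphi=\xi\circ\varphi_H$, where $\varphi_H$ is a monomial parameter for $H$ of the same type $T$.

In the situation of Theorem~\ref{main} we repeat this construction and obtain a chain
\begin{equation}\label{chain}
G\leftarrow G_0,\qquad H_0\leftarrow G_1,\qquad\dots,\qquad H_{r-1}\leftarrow G_r .
\end{equation}
Here $H_i$ is an endoscopic group of $(G_i,\omega_i)$, the group $G_r$ is a torus, and each arrow is a $z$-extension: the source has simply connected derived group and the kernel is a central induced torus, which we take split over $E$. The chain and the maps $\xi_i$ are fixed independently of $\varphi$. A parameter $\varphi$ gives monomial parameters for all groups in the chain. For a group with a split center, we fix the unitary character of the connected split center of its real points which the parameter prescribes, and test functions at infinity transform by its inverse.

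\para{2.4.} We write $\doteq$ for equality up to a nonzero factor which is independent of the test functions being varied. A function $f^H$ is a \emph{transfer} of $f$ if its stable orbital integral at a strongly $G$-regular element $\gamma_H$ is the integral of $\Delta(\gamma_H,\cdot)f$ over the matching stable class of $G$. Both sides are normalized by the Weyl discriminants, and the transfer factor $\Delta$ is the one compatible with the classical Langlands correspondence. We use the following theorems for pairs $(G,\omega)$.

\begin{enumerate}\itemsep=2pt
\item[(E1)] Transfers exist \cite{W1,W2,Ngo,MW}. At infinity a $K$-finite function has a $K$-finite transfer, and the dual map takes stable tempered characters to combinations of twisted tempered characters with the infinitesimal character prescribed by $\xi$ \cite[Chapter~IV]{MW}.
\item[(E2)] At almost all places the homomorphism $\xi^*$ of spherical Hecke algebras is a transfer \cite{Ngo,W2,LMW}. At a place where $G$ and $\omega$ are unramified, a spherical function has transfer zero to every ramified datum (\cite[7.5]{K1}, \cite[Chapter~VII]{MW}).
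\item[(E3)] The sum of the strongly regular elliptic terms in the $\omega$-twisted trace formula of $G$ equals $\sum_{H'}\iota(G,H')\,ST^{H'}(f^{H'})$ \cite[Theorem~6.4.C]{KS}. The sum runs over the classes of elliptic endoscopic data, $\iota(G,H')\ne0$, and $ST^{H'}$ is a weighted sum of stable orbital integrals over the elliptic, strongly $G$-regular stable classes.
\end{enumerate}

\section{The transfer at the finite places}\label{s3}

In this section $G$ and $H$ are as in {\bf 2.3}, and $k=F_v$ is nonarchimedean with a nontrivial additive character $\psi$. Gothic letters denote Lie algebras over $k$.

\para{3.1.} Fix a nondegenerate invariant symmetric form on $\fg$. It induces one on $\ft$ and on the Lie algebra of each endoscopic group, and so defines Fourier transforms. Let $p\colon\fg\to\fc=\ft/W$ be the Chevalley map. For $\beta\in C_c^\infty(\fg)$ let $p_*\beta$ be the function on $\fc(k)$ obtained by integrating over the fibers. At regular semisimple points it is the normalized stable orbital integral. The function $\beta^H$ is a transfer of $\beta$ if
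\[
p_{H*}\beta^H(p_H(Y))=\int_{p^{-1}(p(Y))}\Delta(Y,X)\,\beta(X)\,dX
\]
for all $G$-regular $Y\in\fh$. This is the ordinary transfer for the derived group $G_{\rm sc}$, extended by the identity on the center. The character $\omega$ enters only through the equivariance of $\Delta$.

For $t\in k^\times$ put $\beta_t(X)=\beta(t^2X)$. If $|t|$ is small, the Fourier transform $\widehat{\beta_t}$ is supported near $0$. We then define a function $f_{\beta,t}$, supported near $1$ in $G(k)$, by $f_{\beta,t}(\exp X)=\widehat{\beta_t}(X)$.

\begin{lemma}\label{fourier}
The following statements hold when $|t|$ is small enough in terms of $\beta$ and $\beta^H$.
\begin{enumerate}\itemsep=0pt
\item[a)] If $\beta\ge0$, then $\pi(f_{\beta,t})$ is positive semidefinite for every unitary representation $\pi$.
\item[b)] If $\beta$ is supported on regular elliptic elements, then $f_{\beta,t}$ is a cusp form, that is, its integral over every coset of the unipotent radical of every proper parabolic subgroup is zero.
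\item[c)] If $\beta^H$ is a transfer of $\beta$, then a nonzero multiple of $f_{\beta^H,t}$ is a transfer of $f_{\beta,t}$. If $\beta$ has transfer zero to some endoscopic datum, then so has $f_{\beta,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\beta=\sum c_i1_{X_i+\Lambda}$ with a lattice $\Lambda$, distinct cosets and $c_i\ne0$. Up to a positive factor,
\[
\widehat{\beta_t}(Y)=\sum c_i\,\psi(\langle t^{-2}X_i,Y\rangle)\,1_{t^2\Lambda^\perp}(Y).
\]
On $t^2\Lambda^\perp$ the higher terms of the Campbell--Hausdorff series lie in $t^4$ times a fixed lattice. Hence, for small $|t|$, the set $\exp(t^2\Lambda^\perp)$ is a group and each summand is $c_i$ times a character of it. A character of a compact open subgroup acts by a positive multiple of an orthogonal projection. This proves a).

Let $\mathfrak n$ be the nilradical of a proper parabolic subalgebra. Under the hypothesis of b), the coset $X_i+\Lambda$ does not meet the parabolic subalgebra $\mathfrak n^\perp$. So the $i$-th character is nontrivial on $\exp(\mathfrak n\cap t^2\Lambda^\perp)$, and b) follows.

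Since $\Delta(t^2Y,t^2X)=\Delta(Y,X)$, a multiple of $\beta^H_t$ is a transfer of $\beta_t$. Transfer commutes with the Fourier transform up to a nonzero constant, by Waldspurger's theorem \cite{W1} and the fundamental lemma \cite{Ngo}. Near the identity the transfer factor of the group is a constant multiple of that of the Lie algebra \cite{W1,W2}. This gives the first part of c). The second part says only that certain $\kappa$-orbital integrals vanish, so it does not depend on auxiliary choices for the datum, and it follows in the same way.
\end{proof}

\noindent{\bf 3.2.} Let $\mathcal S\subset\fg$ be the Kostant section attached to a pinning, and put $\Omega=\mathrm{Ad}(G_{\rm sc}(k))\mathcal S(k)$. The set $\Omega$ is open and $p\colon\Omega\to\fc(k)$ is a surjective submersion. So every nonnegative $b\in C_c^\infty(\fc(k))$ is of the form $p_*\beta$ with a nonnegative $\beta\in C_c^\infty(\Omega)$. We call $\beta$ a \emph{Kostant function} for $b$.

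By Kottwitz's theorem \cite[Theorem~5.1]{K2} we can normalize $\Delta$ so that $\Delta(Y,X)=1$ whenever $X\in\Omega$ matches $Y$. Let $\mathrm{pr}\colon\fc_H\to\fc$ be the natural finite map. The definition of transfer now gives

\begin{lemma}\label{kostant}
A Kostant function on $\fh$ for $b\circ\mathrm{pr}$ is a transfer of a Kostant function on $\fg$ for $b$.
\end{lemma}

\noindent{\bf 3.3.} Now let $v=u$ be a place where $T$ is anisotropic modulo the center of $G$. Let $\cO\subset\ft$ be a compact open set of regular elements on which $p$ is injective. For $X\in\cO$ the orbits of $G_{\rm sc}(k)$ in the fiber over $p(X)$ are indexed by $J=H^1(k,T_{\rm sc})$, where $0$ corresponds to the orbit in $\Omega$. As $X$ varies, the $j$-th orbits fill an open set $\Omega_j$ which maps submersively onto $p(\cO)$. By Tate--Nakayama duality, $J$ is dual to the finite group $\hT_{\rm ad}^{\Sigma_u}$, which contains $s$.

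Choose nonnegative $\beta_j\in C_c^\infty(\Omega_j)$ with $p_*\beta_j=1_{p(\cO)}$, and put
\[
\beta^+=\sum_j\beta_j,\qquad \beta^s=\sum_j s(j)^{-1}\beta_j .
\]
Define $\beta_H^+$ in the same way from $H$ and $\cO$. We call a function \emph{balanced} if it is nonnegative, is supported on regular elliptic elements, and has the same integral over all orbits of the simply connected group in each fiber. Thus $\beta^+$ and $\beta_H^+$ are balanced.

\begin{lemma}\label{elliptic}
\leavevmode
\begin{enumerate}\itemsep=0pt
\item[a)] A balanced function has transfer zero to every endoscopic datum whose element $s'$ is not central.
\item[b)] The function $\beta^s$ has transfer zero to every datum not equivalent to $H$ over $k$. A positive multiple of $\beta_H^++\beta'$, with $\beta'$ balanced, is a transfer of $\beta^s$ to $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be an element of the Lie algebra of an endoscopic group $H'$ which matches $X\in\cO$. Its centralizer is identified with $T$, and this carries $s'$ to an element $\kappa_Y\in\hT_{\rm ad}^{\Sigma_u}$. The local datum $H'$ is equivalent to the one constructed from $T$ and $\kappa_Y$. With a suitable sign convention for the duality, $\Delta(Y,\cdot)=\kappa_Y(j)$ on $\Omega_j$.

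If $s'$ is not central, then $\sum_j\kappa_Y(j)=0$. This argument applies to every elliptic torus and proves a).

For $\beta^s$ the integral at $Y$ is $\sum_j\kappa_Y(j)s(j)^{-1}$, which is $|J|$ if $\kappa_Y=s$ and $0$ otherwise. So it vanishes unless $H'$ is equivalent to $H$. For $H'=H$ it is $|J|$ times the characteristic function of a compact open set of regular elliptic classes containing $p_H(\cO)$. We cut the complement of $p_H(\cO)$ in this set into small pieces and construct a balanced function over each piece as above.
\end{proof}

\noindent{\bf 3.4.} Finally let $v$ be split in $E$, with $\xi$ unramified at $v$. Then $G$ and $H$ are split over $k$ and $\omega_v=1$. Let $I$ be an Iwahori subgroup of $G(k)$. The Bernstein elements $\theta_a$ of the Iwahori--Hecke algebra are indexed by the cocharacters $a$ of the split maximal torus. They satisfy $\theta_{a+a'}=\theta_a\theta_{a'}$, and $\theta_0$ is the unit.

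Let $a$ be strictly dominant. Then $\theta_a$ is a multiple of the characteristic function of $Ia(\varpi)I$. Every element of this set is conjugate to $a(\varpi)$ times a unit of the torus, and so is strongly regular and split. The normalized orbital integrals of $\theta_a$ equal $1$ at these elements, see \cite{Fl}. Hence $\theta_a$ has transfer zero to every endoscopic group which is not split over $k$. On split elements the transfer factor for $H$ is an unramified character $\eta$, up to a constant. So a transfer to $H$ is given, up to this constant, by
\begin{equation}\label{iwahori}
\sum_w\eta(wa)\,\theta^H_{wa},
\end{equation}
where $w$ runs over the elements of $W$ for which $wa$ is dominant for $H$.

\section{The transfer at the archimedean places}\label{s4}

\noindent{\bf 4.1.} At infinity we need a substitute for Lemma~\ref{kostant} which applies to a fixed infinitesimal character.

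\begin{lemma}\label{whittaker}
Let $\Theta^H$ be a stable virtual character of $H(F_\infty)$. Suppose it is a combination of irreducible characters with nonnegative coefficients, and that some generic one has positive coefficient. Let $(\varrho,\cV)$ be a unitary representation of $G(F_\infty)$ of finite length, and $B$ a bounded operator intertwining $\varrho\otimes\omega$ with $\varrho$. If
\[
\tr(\varrho(f)B)\doteq\Theta^H(f^H)
\]
for all $K$-finite $f$, then $B$ is nonzero on the sum of the generic irreducible subrepresentations of $\cV$.
\end{lemma}

\begin{proof}
For a Whittaker datum $\mathfrak w$, let $\Wh_{\mathfrak w}$ be the dimension of the space of continuous Whittaker functionals. It is additive in exact sequences and is preserved by parabolic induction \cite{Kos,CHM}, so it is a linear form on virtual characters. On stable virtual characters it does not depend on $\mathfrak w$, because the adjoint group permutes the data transitively and fixes these characters. In particular $\Wh(\Theta^H)>0$.

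For ordinary endoscopy, that is for $\omega=1$, we claim that
\begin{equation}\label{wh}
\Wh_{\mathfrak w}(\text{transfer of }\Theta)=\Wh(\Theta)
\end{equation}
for every stable virtual character $\Theta$, when $\Delta$ has the Whittaker normalization attached to $\mathfrak w$. The stable standard characters span the stable virtual characters \cite[Lemma~18.11]{ABV}. Transfer commutes with parabolic induction and with twisting by characters of the split center of a Levi subgroup. So it suffices to take for $\Theta$ the stable character of a tempered packet. Then both sides equal $1$: a tempered packet has exactly one $\mathfrak w$-generic member, and its coefficient in the transfer is $1$ \cite[Theorem~11.5]{S2}.

In the general case we restrict to the derived group $G_{\rm sc}$. By the Weyl integration formula, the hypothesis is an identity of functions on the regular set. Let $H^\flat$ be the kernel of $H\to G/G_{\rm sc}$. It is the ordinary endoscopic group of $G_{\rm sc}$ with dual group $\hH/Z(\hG)$, and $\Delta$ restricts to a transfer factor for this pair. The restriction of $\Theta^H$ to $H^\flat(F_\infty)$ has the same properties as $\Theta^H$.

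Write $\cV=\bigoplus\tau\otimes M_\tau$ as a representation of $G_{\rm sc}(F_\infty)$. The operator $B$ acts on the finite dimensional spaces $M_\tau$. So the virtual character $\sum\tr(B|M_\tau)\,\Theta_\tau$ is a nonzero multiple of the transfer of the restriction of $\Theta^H$. By \eqref{wh}, $\tr(B|M_\tau)\neq0$ for some generic $\tau$. An irreducible representation of $G(F_\infty)$ which contains $\tau$ is generic.
\end{proof}

\noindent{\bf 4.2.} We also have to separate infinitesimal characters, and we do so with Arthur's multipliers \cite{A2}. Let $\mu$ be a Weyl group invariant function of the infinitesimal character $\nu$ which is the Fourier--Laplace transform of a compactly supported distribution. For a $K$-finite test function $f$ there is another one, $f_\mu$, with $\pi(f_\mu)=\mu(\nu_\pi)\pi(f)$ for all irreducible $\pi$. Stable tempered characters determine stable orbital integrals \cite{S1}. So by (E1) the function $(f^H)_{\mu\circ\xi}$ is a transfer of $f_\mu$. For the same reason, $f_\mu$ has vanishing stable orbital integrals if $f$ has.

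\begin{lemma}\label{separate}
Let $\mathcal N$ be a set of infinitesimal characters with bounded real parts, having only finitely many elements in each bounded set. If $\sum_{\nu\in\mathcal N}|c_\nu|<\infty$ and $\sum c_\nu\mu(\nu)=0$ for all multipliers $\mu$, then all $c_\nu$ are zero.
\end{lemma}

\begin{proof}
Fix $\nu_0\in\mathcal N$. Choose $\mu$ with $\mu(\nu_0)=1$ which is the transform of a smooth function, so that it decreases rapidly on $\mathcal N$. Choose an invariant polynomial $q$ with $q(\nu_0)=1$ which vanishes at the finitely many other points of $\mathcal N$ where $|\mu|\ge1/2$. Apply the hypothesis to $q\mu^m$ and let $m\to\infty$.
\end{proof}

The cuspidal representations of a fixed level which contain one of finitely many $K$-types have infinitesimal characters in such a set $\mathcal N$. Only finitely many of them have a given infinitesimal character.

\section{The transfer of cusp forms from $H$ to $G$}\label{s5}

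\noindent{\bf 5.1.} We keep $G$, $H$, $\omega$ and $\varphi$ as in {\bf 2.3}, and let $U$ be as in Theorem~\ref{main}, with anisotropy understood modulo the center. Let $S\supset U$ be a finite set of finite places outside which $E$, $\xi$ and $\varphi$ are unramified and (E2) holds.

There are only finitely many Galois extensions of $F$ of degree at most $|W||\Sigma|$ which are unramified at the finite places outside $S$. By Chebotarev's theorem we can choose a nonempty finite set $P$ of finite places outside $S$, all split in $E$, with the following property: any of these extensions which is split at all places of $P$ is contained in $E$.

For $v\in S\setminus U$ choose Kostant functions $\beta^+$ and $\beta_H^+$ as in Lemma~\ref{kostant}. For $v\in U$ choose $\beta^+$, $\beta^s$ and $\beta^+_H$ as in {\bf 3.3}. Take $t_v$ so small that Lemma~\ref{fourier} applies to these functions, to the $\beta_j$ and to $\beta'$. Put $f_v^+=f_{\beta^+,t_v}$ and $f^+_{H,v}=f_{\beta^+_H,t_v}$.

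\para{Definition.} A cuspidal representation $\pi$ of $G(\A)$ is \emph{adapted} if
\begin{enumerate}\itemsep=0pt
\item[1)] $\pi_\infty$ is generic and has the infinitesimal character of $\varphi$;
\item[2)] $\tr\pi_v(f_v^+)>0$ for $v\in S$;
\item[3)] $\pi_v$ has Iwahori fixed vectors for $v\in P$;
\item[4)] $\pi_v$ is unramified with Satake parameter $\varphi(\mathrm{Frob}_v)$ at all other finite places.
\end{enumerate}
For $H$ we use $\varphi_H$ and $f^+_{H,v}$ in the same way.

\begin{proposition}\label{step}
If $H$ has an adapted cuspidal representation, then so has $G$.
\end{proposition}

\noindent{\bf 5.2.} We prepare the proof with two lemmas. Let $\mathcal R$ be the regular representation on the cuspidal spectrum, on which $\omega$ acts by multiplication.

\begin{lemma}\label{simple}
Suppose that $f=\bigotimes f_v$ is a cusp form at two finite places and is supported on strongly regular elements at a third. Then $\tr(\mathcal R(f)\omega)$ is the sum of the strongly regular elliptic terms of the twisted trace formula. This holds for any reductive group.
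\end{lemma}

\begin{proof}
For $\omega=1$ this is a form of Arthur's simple trace formula \cite[II, \S7]{A3}. We recall why the factor $\omega$ does no harm. The operator defined by $f$ maps into the cuspidal spectrum, and in Arthur's modified kernel all terms attached to proper parabolic subgroups vanish. So the trace is the absolutely convergent sum, over the strongly regular classes $\mathfrak o$, of the integrals of $\omega(x)\sum_{\gamma\in\mathfrak o}f(x^{-1}\gamma x)$ \cite[Theorem~7.1]{A1}.

A class which is elliptic in a proper Levi subgroup contributes a weighted orbital integral (\cite[\S8]{A1}; see \cite{LW} for the version with $\omega$). Apply the splitting formula for the weight \cite[I, \S7]{A3} to the first of the two places and its complement. In each resulting product, one factor is computed from a constant term of $f$ along a proper parabolic subgroup, over a set of places containing one of the two. That factor is zero.
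\end{proof}

We use test functions $f=\bigotimes f_v$ on $G(\A)$ of the following shape:
\begin{itemize}\itemsep=0pt
\item $f_\infty$ is an arbitrary $K$-finite function;
\item $f_u=f_{\beta^s,t_u}$ for $u\in U$, and $f_v=f_v^+$ for $v\in S\setminus U$;
\item $f_v=\theta_{a_v}$, with $a_v$ strictly dominant, for $v\in P$;
\item $f_v$ is spherical at all other finite places.
\end{itemize}

\begin{lemma}\label{unique}
For such $f$, only the class of $H$ contributes to {\rm(E3)}.
\end{lemma}

\begin{proof}
Let $(H',\cH',s')$ be a datum which contributes. By (E2) and {\bf 3.4}, $H'$ is unramified outside $S$ and split at the places of $P$. Its splitting field has degree at most $|W||\Sigma|$, so $H'$ splits over $E$. By Lemmas~\ref{elliptic} and~\ref{fourier}, $H'$ is equivalent to $H$ over $F_u$ for every $u\in U$. In particular we may assume $s'=s$ in $\hG_{\rm ad}$.

Let $C$ be the group of components of the centralizer of $s$ in $\hG_{\rm ad}\rtimes\Sigma$. It is an extension of $\Sigma$ by $C_0=\pi_0\,\mathrm{Cent}(s,\hG_{\rm ad})$. The group $C_0$ is abelian, since it embeds in the center of the simply connected cover of $\hG_{\rm ad}$, and it acts faithfully on the based root datum of $\hH$.

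The datum $\cH'$ amounts to a homomorphism $W_F\to C$ over $\Sigma$, and equivalence of data is conjugacy under $C_0$. As $H'$ splits over $E$, this homomorphism is trivial on $W_E$. So $\cH$ and $\cH'$ are two sections of $C\to\Sigma$, and they differ by a class in $H^1(\Sigma,C_0)$. This class restricts to zero on each $\Sigma_u$, and is therefore killed by each index $[\Sigma:\Sigma_u]$. Hence it is zero.
\end{proof}

\noindent{\bf 5.3.}
\begin{proof}[Proof of Proposition~\ref{step}]
By Section~\ref{s3} and (E2), a transfer of $f$ is given, up to a nonzero constant, by the function $f^H$ with the following components. At infinity it is a $K$-finite transfer of $f_\infty$. At $u\in U$ it is $f_{\beta_H^++\beta',t_u}$, and at $v\in S\setminus U$ it is $f^+_{H,v}$. At $v\in P$ it is \eqref{iwahori}, and elsewhere it is $\xi^*f_v$.

Lemma~\ref{simple} applies to both $f$ and $f^H$. In the ordinary trace formula for $H$ all proper endoscopic terms vanish, by Lemma~\ref{elliptic}\,a). Together with Lemma~\ref{unique} this gives
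\begin{equation}\label{compare}
\tr(\mathcal R_G(f)\,\omega)\doteq ST^H(f^H)\doteq\tr\mathcal R_H(f^H).
\end{equation}
The second relation remains true if the archimedean component of $f^H$ is replaced by any $K$-finite function.

We now simplify \eqref{compare} in three steps, keeping the components at $S$ fixed.

First replace $f_\infty$ by $(f_\infty)_\mu$. By Lemma~\ref{separate}, the identity between the two traces persists when we keep only the representations whose infinitesimal character is that of $\varphi$, or maps to it under $\xi$. Only finitely many representations remain, and they do not depend on $f$.

Next vary the spherical functions. By linear independence of the characters of the Hecke algebra, we may keep only the representations whose Satake parameters outside $S\cup P$ are those of $\varphi$, or map to them under $\xi$.

Finally, each side is now a finite linear combination of characters of $(a_v)_{v\in P}$. The two sides agree on the strictly dominant cone, so they agree for all $(a_v)$. We put $a_v=0$.

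The result is an identity
\begin{equation}\label{final}
\tr\big(\mathcal R_G(f_\infty)B\mid\cV\big)\doteq\Theta^H(f_\infty^H),\qquad B=\mathcal R_G(f_S)\,\omega .
\end{equation}
Here $\cV$ is the space of cusp forms on $G$ with the infinitesimal character of $\varphi$ and its Satake parameters outside $S\cup P$, which are fixed by the Iwahori subgroups at $P$ and by a sufficiently small open subgroup at $S$. It has finite length under $G(F_\infty)$. It is stable under $\omega$, because $s$ conjugates $\varphi$ to its twist by the cocycle defining $\omega$. On the other side,
\[
\Theta^H=\sum_\sigma m(\sigma)\,\tr\sigma_S(f^H_S)\,\dim\big(\sigma_P^{I}\big)\,\Theta_{\sigma_\infty},
\]
where $\sigma$ runs over the cuspidal representations of $H$ which we have kept, $m(\sigma)$ is the multiplicity and $I$ is the product of the Iwahori subgroups of $H$ at $P$.

The virtual character $\Theta^H$ is stable. Indeed, if the archimedean component of $f^H$ has vanishing stable orbital integrals, then $ST^H(f^H)=0$. This property of the component is preserved by multipliers. So the same three steps, applied to the second relation in \eqref{compare}, show that $\Theta^H$ vanishes on it.

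All coefficients of $\Theta^H$ are nonnegative by Lemma~\ref{fourier}\,a). An adapted representation of $H$ contributes a positive coefficient and is generic at infinity. By Lemma~\ref{whittaker} and \eqref{final}, $B$ is nonzero on the generic part of $\cV$. This part is stable under $\omega$. So there is a cuspidal $\pi$ satisfying 1), 3) and 4) with $\pi_v(f_v)\ne0$ for all $v\in S$.

For $v\in S\setminus U$ this gives 2), since $\pi_v(f_v^+)$ is positive semidefinite. For $u\in U$, at least one of the positive semidefinite operators $\pi_u(f_{\beta_j,t_u})$ is nonzero. Their sum is $\pi_u(f_u^+)$, so 2) holds there too.
\end{proof}

\section{The lift from $T$ to $G$}\label{s6}

We now prove Theorem~\ref{main}. We choose the test functions going down the chain \eqref{chain}, and then construct the representations going up.

\para{6.1.} Write $\fg_0=\fg\oplus\fz_0$ and $\fg_{i+1}=\fh_i\oplus\fz_{i+1}$, where $\fz_i$ is the Lie algebra of the kernel of the $z$-extension. We take these sums orthogonal for the invariant forms. Then $\fg_r=\ft\oplus\fz$ with $\fz=\bigoplus\fz_i$. At each place fix lattices $\Lambda_i\subset\fz_i$.

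At a place $u\in U$ we start from a set $\cO\subset\ft$ as in {\bf 3.3} and use $\cO\times\Lambda_0$ for $G_0$. At any other finite place we start from a Kostant function on $\fg_0$ for the characteristic function of a compact open neighborhood of $0$ in $\fc_{G_0}$. In both cases Section~\ref{s3} leads from $\beta^+_{G_i}$ to $\beta^+_{H_i}$, and we put
\[
\beta^+_{G_{i+1}}=\beta^+_{H_i}\otimes1_{\Lambda_{i+1}} .
\]
This is again a function of the required kind. On the torus $G_r$ we end with a nonnegative function $\beta_r^+$. At $u\in U$ it is positive on $\cO\times\prod\Lambda_i$, and at the other places it is positive near $0$. At each place we use one $t_v$ for the whole chain.

\para{6.2.} The parameter $\varphi_r$ of the torus $G_r$ defines an automorphic character $\chi$. At a finite place $v$, write $\chi_v(\exp Y)=\psi(-\langle X_v,Y\rangle)$ for $Y$ in a fixed small lattice. For small $|t|$, Fourier inversion gives
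\begin{equation}\label{torus}
\chi_v(f_{\beta_r^+,t})=\text{(positive constant)}\cdot\beta_r^+(t^2X_v).
\end{equation}
If $v\notin U$, this is positive for all sufficiently small $|t|$.

Let $v=u\in U$. On $W_E$, the parameter $\varphi_r$ is the product of $\varphi$ and a homomorphism built from the $\xi_i$, which does not depend on $\varphi$. Its restriction to $W_{E_u}$ is the parameter of $\chi_u$ composed with the norm. So if $x$ is a cocharacter of $G_r$, then $x\circ\varphi_r$ is given near $1$ by
\[
\exp y\longmapsto\psi\big(-\mathrm{Tr}_{E_u/F_u}(y\langle X_u,x\rangle)\big).
\]
Its conductor exponent is therefore $\max(0,-\mathrm{val}\langle X_u,x\rangle)+O(1)$, with a bound independent of $\varphi$.

Write $X_u=X'+X''$ with $X'\in\ft$ and $X''\in\fz$. Taking for $x$ the cocharacters of the kernel of $G_r\to T$, we see that $X''$ is bounded. Taking for $x$ lifts of the elements $\alpha\in R$, which are the coroots of $G$, we get
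\[
\mathrm{val}\langle X',\alpha\rangle=-n_u(\alpha)+O(1)
\]
once $N$ is large. The coroots span $\ft$ over $E_u$, since $G$ is semisimple. So the hypothesis on the conductors gives a $t_u$ such that $t_u^2X'$ lies in a compact set of regular elements which depends only on $c$. Moreover $|t_u|\to0$ as $N\to\infty$.

Cover this compact set by finitely many sets $\cO$, and for each of them choose the functions as in {\bf 6.1}. Take $N$ so large that Lemma~\ref{fourier} applies to all of them and that $t_u^2X''\in\prod\Lambda_i$. This fixes $N$. Given $\varphi$, we use a set $\cO$ containing $t_u^2X'$. Then \eqref{torus} is positive at $u$.

\para{6.3.} Now choose $S$ and $P$ as in {\bf 5.1}, simultaneously for all steps of the chain. For $v\in S\setminus U$ choose $t_v$ so small that Lemma~\ref{fourier} applies throughout and \eqref{torus} is positive. Then $\chi$ is an adapted representation of $G_r$.

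Suppose that $G_{i+1}$ has an adapted representation. Its Satake parameters come from ${}^LH_i$. So its central character is trivial on the kernel of $G_{i+1}\to H_i$ at almost all places, and hence everywhere by weak approximation. The $z$-extension is surjective on local, ad\`elic and rational points, so the representation descends to a cuspidal representation of $H_i$. The image of $f^+_{G_{i+1},v}$ on $H_i(F_v)$ is a positive multiple of $f^+_{H_i,v}$. Thus the descended representation is adapted, and by Proposition~\ref{step} the group $G_i$ has an adapted representation.

In this way we reach $G_0$, and descend once more to a cuspidal representation $\pi$ of $G$. It has properties 1 and 2 of Theorem~\ref{main}. For $u\in U$ the cusp form $f_u^+$ acts nontrivially on it, so $\pi_u$ is supercuspidal. This completes the proof. \qed

\section{An application to the cohomology of arithmetic groups}\label{s7}

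\noindent{\bf 7.1.} Let $G$ be absolutely simple and simply connected. Let $\Sigma_G$ be the group of diagram automorphisms through which $W_F$ acts on $\hG$. Let $w_0\in W$ be the longest element, put $\vartheta=-w_0$, and let $D$ be the group generated by $\Sigma_G$ and $\vartheta$.

\begin{lemma}\label{tori}
Suppose that $G$ is not $SL(2m+1)$. Then there are a subgroup $\Sigma_0\subset W^D$ containing $w_0$ and a Galois extension $L/\Q$ with group $\Sigma_0$, in which complex conjugation is $w_0$, with the following property. The action of $W_F$ on $\hT$ through $\Sigma_0\times\Sigma_G$ is good and admits a set $U$ as in Theorem~\ref{main}.
\end{lemma}

\begin{proof}
Suppose first that $\vartheta\in\Sigma_G$, which includes the case $\vartheta=1$. Take $\Sigma_0=\{1,w_0\}$. The action is good by Lemma~\ref{good}\,b). The Sylow subgroups of $\Sigma_G\subset S_3$ are cyclic. Choose a set $U$ of at least two places such that their Frobenius elements include a generator of a Sylow subgroup for each prime, and include only $\vartheta$ if $\vartheta\neq1$. We take them above odd primes which are unramified in the splitting field of $G$. Let $L$ be an imaginary quadratic field ramified at these primes. Then $\Sigma_u$ is generated by $w_0$ and the Frobenius element. It contains $-1$, and the indices have greatest common divisor $1$.

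Otherwise $G$ is split of type $A_{2m-1}$, $D_n$ with $n$ odd, or $E_6$. In each case we find a good cyclic group $\Sigma_0\ni w_0$ without nonzero fixed vectors. Such a group commutes with $\vartheta$.

For $A_{2m-1}$ take a $2m$-cycle whose $m$-th power is $w_0$. Label the coordinates by $\Z/2m$ so that the cycle is a shift, and put $s(e_i-e_j)=\zeta^{i-j}$ with $\zeta$ a primitive $2m$-th root of unity. Then $s$ is invariant and $R_s=\emptyset$.

For $D_n$ write $n-1=2^kl$ with $l$ odd. Take a signed permutation with $l$ negative cycles of length $2^k$ on the first $n-1$ coordinates, which changes the sign of the last coordinate. It lies in $W$, it has no fixed vector, and its $2^k$-th power is $w_0$. Lemma~\ref{good}\,a) applies.

For $E_6$ the roots with $w_0\alpha=-\alpha$ form a subsystem $D_4$. The centralizer of $w_0$ in $W$ is the full automorphism group of this subsystem. Let $\gamma$ in it be a diagram automorphism of $D_4$ of order $3$. It rotates the plane orthogonal to $D_4$, so $\Sigma_0=\langle w_0,\gamma\rangle$ is cyclic of order $6$ and has no fixed vector. The other roots project to six vectors $\pm\epsilon_1,\pm\epsilon_2,\pm\epsilon_3$ of this plane, with $\epsilon_1+\epsilon_2+\epsilon_3=0$. The element $\gamma$ permutes the $\epsilon_i$ and $w_0$ fixes them. Sending each $\epsilon_i$ to the same primitive cube root of unity gives an invariant $s$ with $R_s=D_4$. Now Lemma~\ref{good}\,b) applies.

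In these three cases let $d=|\Sigma_0|$. Choose a prime $\ell\equiv d+1\pmod{2d}$ unramified in $F$, and let $L$ be the subfield of degree $d$ of $\Q(\zeta_\ell)$. It is cyclic, imaginary and linearly disjoint from $F$. For $U$ take two places which are inert in $FL$.
\end{proof}

\noindent{\bf 7.2.} Let $\lambda$ be a dominant weight of $G$ fixed by $D$, for example $\lambda=0$. Let $V_\lambda$ be the tensor product, over all embeddings $F\to\C$, of the irreducible representations with highest weight $\lambda$. It is self-dual. Let $K_\infty$ be a maximal compact subgroup of the connected group $G_\infty=G(F_\infty)$, and put
\[
l_0=\mathrm{rank}\,G_\infty-\mathrm{rank}\,K_\infty,\qquad 2q_0+l_0=\dim G_\infty/K_\infty .
\]

\begin{theorem}\label{coh}
Let $F$ be any number field, and let $G$ be a quasi-split, absolutely simple, simply connected group over $F$ other than $SL(2m+1)$. Then $G$ has a cuspidal representation $\pi$ with $\pi_\infty=A_{\fq}(\lambda)$ for a $\theta$-stable Borel subalgebra $\fq$. Consequently there is a congruence subgroup $\Gamma\subset G(F)$ with
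\[
H^j_{\rm cusp}(\Gamma,V_\lambda)\ne0\qquad\text{for } q_0\le j\le q_0+l_0 .
\]
\end{theorem}

\begin{proof}
Put $\widehat M=(\hG^D)^\circ$. It has the maximal torus $\hT_M=(\hT^D)^\circ$ and the Weyl group $W^D$, and $w_0$ acts on $\hT_M$ by inversion. The group $\widehat M$ contains a principal $SL(2)$ of $\hG$, so the half sum of its positive coroots is the weight $\rho$ of $G$. Also $\lambda$ is a cocharacter of $\hT_M$. Hence there is a discrete series parameter $W_\R\to\widehat M$ which normalizes $\hT_M$ and is $z\mapsto(z/\bar z)^{\lambda+\rho}$ on $\C^\times$.

Let $T_0$ be the $\Q$-torus dual to $\hT_M$, with the Galois action given by Lemma~\ref{tori}. There are monomial parameters $W_\Q\to\widehat M$ of type $T_0$ \cite[2.6]{LS}, and we can twist them by automorphic characters of $T_0$. Since $T_0(\R)$ is compact, each of its characters extends to an automorphic character. So there is such a parameter $\varphi_0$ whose real component is the discrete series parameter above.

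The group $\Sigma_G$ fixes $\widehat M$, so $\varphi(w)=\varphi_0(w)\rtimes w$ defines a parameter $W_F\to\LG$. It normalizes $\hT$, which is the centralizer of $\hT_M$, and its type $T$ is the one in Lemma~\ref{tori}. Because $-(\lambda+\rho)=w_0(\lambda+\rho)$, its infinitesimal character is $\lambda+\rho$ at every embedding of $F$.

We now twist $\varphi$ so that the conditions at $U$ hold. For $u\in U$ fix a regular element $X_u\in\ft(F_u)$. For small $|t|$, consider the character $\exp Y\mapsto\psi(\langle t^{-2}X_u,Y\rangle)$ of a fixed compact open subgroup of $T(F_u)$. Extend it to a character of finite order of $T(E_u)$, which is a product of copies of $E_u^\times$. By the Grunwald--Wang theorem there is an automorphic character of finite order of $T$ over $E$ with these components at the chosen places above $U$, and with trivial components at the other places above $U$. Restrict it to $T(\A)$ and twist $\varphi$ by the result. The infinitesimal character does not change. As $|t|\to0$, the numbers $n_u(\alpha)$ tend to infinity and their differences stay bounded.

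Theorem~\ref{main} now gives a cuspidal $\pi$ such that $\pi_\infty$ is generic and has the infinitesimal character of $V_\lambda$. By Salamanca-Riba's theorem \cite{SR}, $\pi_\infty=A_{\fq}(\lambda)$ for some $\fq=\mathfrak l\oplus\mathfrak u$. The Gelfand--Kirillov dimension of this module is at most $\dim\mathfrak u$. For a generic representation it is the number of positive roots \cite{Kos,V}. So $\fq$ is a Borel subalgebra.

By \cite{VZ}, the $(\fg_\infty,K_\infty)$-cohomology of $\pi_\infty\otimes V_\lambda$ in degree $q_0+i$ is $\bigwedge^i\C^{l_0}$. A compact open subgroup which fixes a nonzero vector in the finite part of $\pi$ defines the required $\Gamma$, by strong approximation.
\end{proof}

\noindent{\bf 7.3.} Inner forms are reached by one more comparison. It includes anisotropic groups, and so cocompact lattices.

\begin{theorem}\label{inner}
Let $G$ and $\lambda$ be as in Theorem~\ref{coh}, with $\lambda$ regular. Let $G'$ be an inner form of $G$ which is quasi-split at all finite places. Then $G'$ has a cuspidal representation $\pi'$ with $\pi'_\infty=A_{\fq}(\lambda)$ for a $\theta$-stable Borel subalgebra $\fq$. In particular this holds for every group of type $G_2$, $F_4$ or $E_8$ over every number field.
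\end{theorem}

\begin{proof}
Identify $G'(F_v)$ with $G(F_v)$ at the finite places, and take $S$ so large that the hyperspecial subgroups outside $S$ correspond. The proof of Theorem~\ref{coh} gives an adapted representation of $G=G_0$.

Let $f'$ and $f$ be test functions on $G'$ and $G$ with the same finite components: $f_v^+$ for all $v\in S$, $\theta_{a_v}$ for $v\in P$, and spherical functions elsewhere. Let $f_\infty$ be a transfer of $f'_\infty$. By Lemmas~\ref{simple} and~\ref{elliptic}\,a),
\[
\tr\mathcal R_{G'}(f')\doteq ST^G(f)\doteq\tr\mathcal R_G(f).
\]
The three steps of {\bf 5.3} give a nonzero stable combination $\Theta^G$ of unitary characters with the infinitesimal character of $V_\lambda$. They also show that its transfer to $G'(F_\infty)$ is a combination of characters of archimedean components of cuspidal representations of $G'$.

As $\lambda$ is regular, on each of the two groups the irreducible unitary representations with this infinitesimal character are the $A_{\fq}(\lambda)$ with $\fq$ a Borel subalgebra \cite{SR}. They form one nonempty tempered packet. So $\Theta^G$ is a nonzero multiple of the stable character of the packet of $G(F_\infty)$. Its transfer is then a nonzero multiple of the stable character of the packet of $G'(F_\infty)$ \cite{S1}, and $\pi'$ exists.

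Groups of type $G_2$, $F_4$ and $E_8$ are split at every finite place, which gives the last statement.
\end{proof}

\noindent{\bf Remark.} For $SL(2)$ over $\Q(i)$, Theorem~\ref{coh} gives the classical nonvanishing in degrees $1$ and $2$ with which \cite{OS} ends. For $SL(2m+1)$ the construction of {\bf 7.1} fails, because the centralizer of $w_0$ in $W$ has a nonzero fixed vector. We have no result for this group over a general number field.

\end{document}
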